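\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\sg}{{\mathsf g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\id}{\mathrm{id}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
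\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\title[Superrigidity for lattices in $\SL_3(\R)$]{W$^*$-superrigidity for lattices in $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in $\SL_3(\R)$, for instance $\SL_3(\Z)$. We prove that every isomorphism between $L(\Gamma)$ and the von Neumann algebra of a countable group comes from an isomorphism of the groups. This confirms Connes' rigidity conjecture for these lattices. We also describe the irreducible embeddings between their von Neumann algebras, show that $L(\Gamma)$ has trivial fundamental group, and locate the amenable subalgebras of a tensor product which are invariant under an irreducible copy of $\Gamma$. These results follow from a superrigidity theorem of Margulis--Zimmer type for actions on semifinite von Neumann algebras.
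\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

Let $\Gamma$ be a countable discrete group, and let $u_\gamma$, $\gamma\in\Gamma$, be the unitaries generating $L(\Gamma)$. The theory of invariant subalgebras takes these unitaries as given and shows that, in many cases, a subalgebra which they normalise must come from the group or from one of its actions. We ask whether the unitaries themselves can be recovered from the von Neumann algebra. The group is called \emph{W$^*$-superrigid} if $L(\Gamma)\cong L(\Sigma)$ implies $\Gamma\cong\Sigma$ for every countable group $\Sigma$.

For higher rank lattices, the invariant subalgebras of $L(\Gamma)$ were determined by Alekseev and Brugger~\cite{AB} and by Kalantar and Panagopoulos~\cite{KP}. Subalgebras of the crossed product of the Poisson boundary were studied by Boutonnet and Houdayer~\cite{BH}, Amrutam and Hartman~\cite{AH}, and Zhou~\cite{Zh1}. Amrutam, Dudko, Jiang and Skalski~\cite{ADJS} treated trace-preserving crossed products and tensor products. Behind much of the work on lattices stands Connes' rigidity conjecture; see \cite[Section~5]{Ho} and \cite{Zh1}.

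Connes conjectured that ICC groups with property (T) are determined by their von Neumann algebras~\cite{Co82}. The first W$^*$-superrigid groups were constructed by Ioana, Popa and Vaes~\cite{IPV}, and the first ones with property (T) by Chifan, Ioana, Osin and Sun~\cite{CIOS}. The conjecture is now known to fail in general; see~\cite{Zh2}. These counterexamples leave untouched the case of higher rank lattices, where the conjecture is suggested by the theorems of Mostow and Margulis~\cite{Jo}. Bekka~\cite{Be} and Peterson~\cite{Pe} identified the finite factor generated by a representation of such a lattice. Their theorems do not describe the position of the representation inside a given factor, which is the issue here. Our main result settles the conjecture for lattices in $\SL_3(\R)$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a lattice in $\SL_3(\R)$, let $\Sigma$ be any countable group, with canonical unitaries $v_s\in L(\Sigma)$, and let $\theta\colon L(\Gamma)\to L(\Sigma)$ be a $*$-isomorphism. Then there are an isomorphism $\delta\colon\Gamma\to\Sigma$, a character $\chi\colon\Gamma\to\mathbb T$ and a unitary $w\in L(\Sigma)$ such that
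\[
\theta(u_\gamma)=\chi(\gamma)\,w\,v_{\delta(\gamma)}\,w^*\qquad(\gamma\in\Gamma).
\]
In particular, $\SL_3(\Z)$ is W$^*$-superrigid.
\end{thm}

To our knowledge, no lattice in a simple Lie group of higher rank was previously known to be W$^*$-superrigid. We can also describe embeddings. Recall that an embedding $L(\Gamma)\to L(\Lambda)^t$ into an amplification defines an $L(\Gamma)$-$L(\Lambda)$-bimodule, and hence a unitary representation of $\Gamma\times\Lambda$.

\begin{thm}\label{thm:embeddings}
Let $\Gamma$ and $\Lambda$ be lattices in $\SL_3(\R)$, let $t>0$, and let $L(\Gamma)\to L(\Lambda)^t$ be a unital normal embedding with trivial relative commutant. Then $t$ is an integer. Moreover, some automorphism $\delta$ of $\SL_3(\R)$ maps a finite index subgroup $\Gamma_0<\Gamma$ into $\Lambda$, and the associated representation of $\Gamma\times\Lambda$ is induced from a finite-dimensional representation of $\{(\gamma,\delta(\gamma))\mid\gamma\in\Gamma_0\}$.
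\end{thm}

Connes showed that the fundamental group and the outer automorphism group of $L(\Gamma)$ are countable~\cite{Co80}. The two theorems compute them.

\begin{cor}\label{cor:out}
Let $\Gamma$ be a lattice in $\SL_3(\R)$. Then $L(\Gamma)$ has trivial fundamental group, and $\Out(L(\Gamma))\cong\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma)$. In particular, $\Out(L(\SL_3(\Z)))\cong\Z/2\Z$.
\end{cor}

The proof of Theorem~\ref{thm:main} passes through a result on invariant subalgebras of tensor products. Amenable subalgebras invariant under a diagonal action were located in \cite[Proposition~5.5]{ADJS}. We need the corresponding statement for a copy of $\Gamma$ whose position is not known in advance. The symbol $\prec$ denotes Popa's intertwining~\cite{Po}.

\begin{thm}\label{thm:invariant}
Let $\Gamma$ and $\Lambda$ be lattices in $\SL_3(\R)$, let $Q$ be a tracial von Neumann algebra with separable predual, and let $\pi\colon\Gamma\to\mathcal U(Q\bar\otimes L(\Lambda))$ be a homomorphism. Suppose that $\pi(\Gamma)$ has trivial relative commutant and that $\pi(\Gamma)''\nprec Q\otimes1$. Let $A\subseteq Q\bar\otimes L(\Lambda)$ be an amenable von Neumann subalgebra normalised by $\pi(\Gamma)$. Then for every $\epsilon>0$ there is a finite set $F\subseteq\Lambda$ such that every unitary of $A$ is within $\epsilon$ of $\sum_{\lambda\in F}Q\otimes u_\lambda$ in the $L^2$-norm.
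\end{thm}

All these results rest on the next theorem. A \emph{coupling} is a semifinite von Neumann algebra with commuting actions $\alpha$ and $\beta$ of two groups, the second of which has a fundamental domain of finite trace. Definition~\ref{def:coupling} adds two nondegeneracy conditions. This is a one-sided version of the von Neumann couplings of Ishan, Peterson and Ruth~\cite{IPR}. We write $\iota$ for the automorphism $g\mapsto{}^tg^{-1}$ of $\SL_3(\R)$.

\begin{thm}\label{thm:coupling}
Let $\cD$ be a coupling of two copies of $\SL_3(\R)$, or of two lattices in $\SL_3(\R)$. Then there are $\sigma\in\{\id,\iota\}$ and a projection-valued Borel measure $\sE$ on $\SL_3(\R)$, with values in $\cD$ and total mass $1$, such that
\[
\alpha_g\beta_h(\sE(E))=\sE\bigl(hE\sigma(g)^{-1}\bigr)
\]
for all Borel sets $E$ and all $g,h$ in the acting groups.
\end{thm}

For commutative $\cD$, this is the consequence of Zimmer's cocycle superrigidity~\cite{Zi} which underlies Furman's work on measure equivalence~\cite{Fu}. Our scheme is that of Margulis and Zimmer, as recast by Bader and Furman~\cite{BF}: construct a boundary map invariant under a noncompact subgroup, and let the normaliser of this subgroup act. The boundary limits which we take are of the kind used in \cite{Oz,BIP}. They are operator-valued measures, which need not be projection-valued and need not commute, so the classical device of forming the product of two boundary maps is not available.

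Two observations replace it. First, the product of the values of two boundary maps on suitable sets has finite trace, so the Howe--Moore theorem applies to it. Second, an ergodic integrable action of a Lie group on a von Neumann algebra admits a completely positive map into the centre which commutes with all symmetries of the action (Proposition~\ref{prop:centre}). The proof of the latter combines the multiplicity estimate of H\o egh-Krohn, Landstad and St\o rmer~\cite{HLS} with the idea behind Connes' construction of hypertraces from finitely summable spectral triples~\cite{Co89}.

The argument uses the geometry of the projective plane. We do not treat lattices in other groups, including $\SL_n(\R)$ for $n\geq4$.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} introduces couplings, framed points and observables. Section~\ref{sec:ergodic} concerns ergodic integrable actions and can be read independently. Theorem~\ref{thm:coupling} is proved in Section~\ref{sec:superrigidity}, and Theorem~\ref{thm:invariant} in Section~\ref{sec:invariant}. In Section~\ref{sec:group} we deduce Theorems~\ref{thm:main} and~\ref{thm:embeddings} and Corollary~\ref{cor:out}.

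\section{Preliminaries}\label{sec:prelim}

Von Neumann algebras have separable predual, groups are locally compact and second countable, and actions are continuous. Weak convergence means $\sigma$-weak convergence, and ucp means unital completely positive. For a trace $\Tr$ and positive $x,y$, we write $\Tr(xy)$ for $\|x^{1/2}y^{1/2}\|_2^2\in[0,\infty]$. We use two standard facts.

\begin{enumerate}
\item[(F1)] If a group of automorphisms of a von Neumann algebra preserves a state, not necessarily normal, then the standard Hilbert space contains a net of unit vectors which is asymptotically invariant under each element of the group. This follows from Day's convexity argument and the Powers--St\o rmer inequality.
\item[(F2)] Let $H\times T$ act on $\cB$, and let $P<H$ be closed. Suppose that the centre of $\cB$ contains a unital copy of $L^\infty(H/P)$, on which $H$ acts by translation and $T$ trivially. Then there is an action of $P\times T$ on a von Neumann algebra $\cB_0$ such that
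\[
\cB\cong\{F\in L^\infty(H,\cB_0)\mid F(hp)=p^{-1}F(h)\text{ for }p\in P\}.
\]
Here $H$ acts by left translation, $T$ acts pointwise, and $L^\infty(H/P)$ corresponds to the scalar functions. This is the imprimitivity theorem; see \cite[Section~X.4]{Ta}.
\end{enumerate}

\subsection{Couplings}

\begin{definition}\label{def:coupling}
Let $G$ and $H$ be unimodular groups. A \emph{coupling} of $G$ and $H$ is a von Neumann algebra $\cD$ with a faithful normal semifinite trace $\Tr$ and commuting trace-preserving actions $\alpha$ of $G$ and $\beta$ of $H$ such that
\begin{enumerate}
\item[\textup{(a)}] there is $e\in\cD_+$ with $\Tr(e)<\infty$ and $\int_H\beta_h(e)\,dh=1$;
\item[\textup{(b)}] the only elements of $\cD$ fixed by both actions are the scalars;
\item[\textup{(c)}] $L^2(\cD)$ contains no nonzero $G$-invariant vector.
\end{enumerate}
\end{definition}

For discrete $H$ the integral is a sum. Normalise the trace so that $\Tr(e)=1$. Let $\cM=\cD^H$, let $\tau=\Tr(e\,\cdot)$ on $\cM$, and put $\cI(x)=\int_H\beta_h(x)\,dh$. Invariance of the trace gives $\Tr=\tau\circ\cI$ on $\cD_+$.

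We call $b\in\cD_+$ \emph{integrable} if $\cI(b)$ is bounded. In this case
\begin{equation}\label{eq:tau}
\Tr(bz)=\tau(\cI(b)z)\qquad(z\in\cM).
\end{equation}
Thus $\tau$ does not depend on the choice of $e$, and it is a faithful normal $G$-invariant tracial state. The integrable elements form a hereditary cone with weakly dense span, so the functionals $\Tr(b\,\cdot)$ span a dense subspace of $\cD_*$.

For integrable $b$ and a bounded Borel function $F$ on $H$, let
\[
\Pi_b(F)=\int_HF(h)\beta_h(b)\,dh .
\]
Writing $\check F(h)=F(h^{-1})$, we have, for integrable $b$ and $b'$,
\begin{equation}\label{eq:symmetry}
\Tr\bigl(b'\,\Pi_b(F)\bigr)=\Tr\bigl(b\,\Pi_{b'}(\check F)\bigr).
\end{equation}

From now on $G=H=\SL_3(\R)$, and we keep both letters to indicate which action is meant. By the Howe--Moore theorem~\cite{HM}, in any unitary representation of $G$ a vector fixed by a noncompact closed subgroup $T$ is fixed by $G$. For a coupling of $G$ and $H$ this gives
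\begin{equation}\label{eq:HM}
L^2(\cM)^T=\C1\quad\text{and}\quad L^2(\cD)^T=\{0\}.
\end{equation}

\subsection{Framed points}

Let $X$ be the real projective plane and $\cF$ the manifold of its flags. A \emph{framed point} is a linear surjection $y\colon\R^3\to\R^2$, taken up to a scalar. We denote the space of framed points by $Y$, and let $\kappa\colon Y\to X$ be the map $\kappa(y)=\ker y$. The group $\SL_3(\R)$ acts transitively on $Y$ by $hy=y\circ h^{-1}$. The group $J=\PGL_2(\R)$ acts by $jy=j\circ y$. These actions commute, and $J$ is simply transitive on each fibre of $\kappa$.

Let $y_0(v)=(v_2,v_3)$ and $x_0=\kappa(y_0)$. We use the following subgroups of $\SL_3(\R)$.
\begin{itemize}
\item $P$ is the stabiliser of $x_0$, and $N\cong\R^2$ is its unipotent radical.
\item $R$ is the stabiliser of $y_0$. It is the kernel of the surjection $\varrho\colon P\to J$ given by the action on $\R^3/x_0$, and $py_0=\varrho(p)^{-1}y_0$ for $p\in P$.
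\item $S\cong\SL_2(\R)$ is the lower right block.
\end{itemize}
The element $a=\operatorname{diag}(4,\frac12,\frac12)$ commutes with $S$, and $a^{-n}ua^n\to1$ for all $u\in N$.

\begin{lem}\label{lem:pairs}
Let $Y^{(2)}=\{(y,y')\in Y\times Y\mid\ker y\neq\ker y'\}$. The map
\[
Y^{(2)}\to\PP^1\times\PP^1,\qquad(y,y')\mapsto\bigl(y(\ker y'),\,y'(\ker y)\bigr),
\]
is a principal $H$-bundle and is equivariant for $J\times J$.
\end{lem}

\begin{proof}
The map is $H$-invariant and $J\times J$-equivariant, and $J\times J$ is transitive on the target. It therefore suffices to examine the fibre over $([1:0],[1:0])$. For a pair in this fibre, the second coordinates of $y$ and of $y'$ vanish on both kernels, so they are proportional. Hence the pair can be written as $y=(\phi_1,\phi_3)$, $y'=(\phi_2,\phi_3)$, where $(\phi_1,\phi_2,\phi_3)$ is a basis of the dual of $\R^3$, unique up to a common scalar. The group $\PGL_3(\R)\cong H$ acts simply transitively on such bases.
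\end{proof}

\subsection{Observables}

Fix a coupling $\cD$ of $G$ and $H$, and let $Z$ be a locally compact second countable $H$-space. An \emph{observable on $Z$} is a Borel measure $\Theta$ on $Z$ with values in $\cD_+$ such that $\Theta(Z)=1$ and $\beta_h(\Theta(E))=\Theta(hE)$. We also write $\Theta(f)=\int f\,d\Theta$. The observable is \emph{sharp} if its values are projections. Observables can be pushed forward by $H$-equivariant maps, and $G$ acts on them through $\alpha$.

\begin{lem}\label{lem:sharp}
Let $\Theta$ and $\Theta'$ be observables on $Z$ such that $\Theta(C)\Theta'(C')=0$ for all disjoint compact sets $C,C'$. Then $\Theta=\Theta'$, and this observable is sharp.
\end{lem}

\begin{proof}
By inner regularity, $\Theta(E)\Theta'(E^c)=\Theta(E^c)\Theta'(E)=0$ for every Borel set $E$. Thus $\Theta(E)=\Theta(E)\Theta'(E)=\Theta'(E)$.
\end{proof}

The next lemma plays the nonamenability of $S$ against the amenability of the action of $H$ on $\cF$.

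\begin{lem}\label{lem:flags}
There is no $S$-invariant observable on $\cF$.
\end{lem}

\begin{proof}
We first note that $\cD$ has no $S$-invariant state. Otherwise (F1) gives asymptotically $S$-invariant unit vectors in $L^2(\cD)$. By \eqref{eq:HM}, their spectral measures for $N$ are concentrated on $\widehat N\setminus\{0\}\cong\R^2\setminus\{0\}$. Projecting these measures to $\PP^1$ and passing to a limit yields an $S$-invariant probability measure on $\PP^1$, which does not exist.

Suppose that $\Theta$ is an observable on $\cF$ with values in $\cD^S$. There is a linear map $v$ from $C(\cF)$ to bounded columns with entries in $\cD^S$ such that $v(f)^*v(f')=\Theta(\bar ff')$. To obtain it, take the minimal Stinespring dilation of $\Theta$, lift the commutant of $\cD^S$ to the dilation space, and embed the resulting module in a multiple of the original Hilbert space.

The action of $H$ on $\cF$ is topologically amenable~\cite{AD}. So there are $m_i\in C_c(\cF\times H)$ with $\int_H|m_i(z,h)|^2dh=1$ for all $z$, such that for each $k\in H$
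\[
\epsilon_i(k)^2:=\sup_{z\in\cF}\int_H|m_i(k^{-1}z,k^{-1}h)-m_i(z,h)|^2dh\longrightarrow0 .
\]
Let $f_{i,h}(z)=m_i(hz,h)$, and define
\[
\Phi_i(x)=\int_H\beta_h\bigl(v(f_{i,h})^*\,x\,v(f_{i,h})\bigr)\,dh\qquad(x\in\cD).
\]
Since $\beta_h\Theta(|f_{i,h}|^2)=\Theta(|m_i(\cdot,h)|^2)$, the map $\Phi_i$ is ucp. It commutes with $\alpha_g$ for $g\in S$. The element $\beta_k\Phi_i(x)$ is given by the same formula with $f_{i,k^{-1}h}$ in place of $f_{i,h}$, and
\[
\int_H\beta_h\Theta\bigl(|f_{i,k^{-1}h}-f_{i,h}|^2\bigr)\,dh\leq\epsilon_i(k)^2 .
\]
By the Cauchy--Schwarz inequality, $\|\beta_k\Phi_i(x)-\Phi_i(x)\|\leq2\epsilon_i(k)\|x\|$. A pointwise weak limit point $\Phi$ of $(\Phi_i)$ therefore maps $\cD$ into $\cM$. Then $\tau\circ\Phi$ is an $S$-invariant state on $\cD$, a contradiction.
\end{proof}

\section{Ergodic integrable actions}\label{sec:ergodic}

In this section $J$ is any unimodular Lie group, acting on a von Neumann algebra $\cN\subseteq\mathbb B(\cH)$. We assume that the action is \emph{ergodic}, meaning that $\cN^J=\C1$, and \emph{integrable}, meaning that $\int_Jj(x)\,dj$ is bounded for some nonzero $x\in\cN_+$. A \emph{symmetry} is an automorphism of $\cN$ which commutes with $J$.

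By ergodicity, the formula $\int_Jj(x)\,dj=\phi(x)1$ defines a faithful normal weight $\phi$ on $\cN$. It is invariant under $J$ and under all symmetries. The left ideal $\mathfrak n=\{x\mid\phi(x^*x)<\infty\}$ is nonzero and $J$-invariant, hence weakly dense. By polarisation,
\begin{equation}\label{eq:orthogonality}
\int_J\langle j(x)\eta,j(x')\eta'\rangle\,dj=\phi(x'^*x)\langle\eta,\eta'\rangle
\qquad(x,x'\in\mathfrak n,\ \eta,\eta'\in\cH).
\end{equation}

\begin{proposition}\label{prop:centre}
The following assertions hold.
\begin{enumerate}
\item[\textup{(i)}] The centre $Z(\cN)$ is equivariantly isomorphic to $L^\infty(J/J_1)$ for a closed subgroup $J_1<J$.
\item[\textup{(ii)}] There is a ucp map $\mathbb E\colon\cN\to Z(\cN)$ which commutes with all symmetries.
\item[\textup{(iii)}] If a group $T$ of symmetries preserves a state on $\cN$, then for every nonempty compact $J$-space $Z$ there is a $J$-equivariant ucp map $C(Z)\to\cN^T$.
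\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $Z(\cN)=L^\infty(\Omega)$ for an ergodic standard $J$-space $\Omega$. Take nonzero $x\in\mathfrak n$ and $\eta\in\cH$. For Borel sets $E,E'\subseteq\Omega$, equation~\eqref{eq:orthogonality} gives
\[
\int_J\|1_{jE}1_{E'}\,j(x)\eta\|^2dj=\phi(x^*1_Ex)\,\|1_{E'}\eta\|^2 .
\]
The left side is the value on $E\times E'$ of a measure concentrated on the orbit equivalence relation. The right side is a nonzero product of absolutely continuous measures. By Fubini's theorem, some orbit is not null. By ergodicity, it is conull.

(ii) Call $x\in\cN$ smooth if $j\mapsto j(x)$ is smooth in norm. Let $\mathfrak s$ be the space of smooth elements all of whose derivatives, including the one of order zero, lie in $\mathfrak n$. It contains the convolutions of elements of $\mathfrak n$ with test functions, so it is weakly dense. It is stable under left multiplication by smooth elements.

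Fix a basis of the Lie algebra of $J$. For a word $w$ in this basis, let $\partial_w$ denote the corresponding iterated derivative. For $0<t\leq1$, equip $\mathfrak s$ with the pre-Hilbert norm
\[
\|x\|_t^2=\sum_{|w|\leq\dim J}t^{2|w|}\,\phi\bigl((\partial_wx)^*\partial_wx\bigr),
\]
and choose an orthonormal basis $(x_i)$ contained in $\mathfrak s$.

Given finitely many vectors $\eta_i\in\cH$, consider $F(j)=\sum_ij(x_i)\eta_i$. Its left-invariant derivatives are $\partial_wF(j)=\sum_ij(\partial_wx_i)\eta_i$. By \eqref{eq:orthogonality},
\[
\sum_{|w|\leq\dim J}t^{2|w|}\int_J\|\partial_wF(j)\|^2dj=\sum_i\|\eta_i\|^2 .
\]
The Sobolev inequality at the identity of $J$ gives $\|\sum_ix_i\eta_i\|^2\leq C_t\sum_i\|\eta_i\|^2$. In other words, $\sum_ix_ix_i^*\leq C_t$. The same argument with a single element shows that $\|x\|\leq C_t^{1/2}\|x\|_t$ on $\mathfrak s$. We may thus define a completely positive map
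\[
\Phi_t\colon\cN\to\cN,\qquad\Phi_t(y)=\sum_ix_i\,y\,x_i^* .
\]
For $y\geq0$, the number $\langle\Phi_t(y)\eta,\eta\rangle$ is the squared Hilbert--Schmidt norm of the bounded antilinear map $x\mapsto y^{1/2}x^*\eta$ on $(\mathfrak s,\|\cdot\|_t)$. This has three consequences.

First, $\Phi_t$ does not depend on the basis. Since symmetries act unitarily on $\mathfrak s$, they commute with $\Phi_t$. Second, $h_t:=\Phi_t(1)$ has trivial kernel, because $\mathfrak s$ is weakly dense. Third, let $u$ be a smooth unitary. By the Leibniz rule, left multiplication by $u$ or $u^*$ has norm at most $1+C_ut$ on $(\mathfrak s,\|\cdot\|_t)$, with $C_u$ independent of $t$. Since $u\Phi_t(y)u^*=\sum_i(ux_i)y(ux_i)^*$, we obtain
\begin{equation}\label{eq:almost}
c^{-1}\Phi_t(y)\leq u\Phi_t(y)u^*\leq c\,\Phi_t(y)\qquad(y\geq0),
\end{equation}
where $c=(1+C_ut)^2$.

It remains to normalise $\Phi_t$ without losing \eqref{eq:almost}. Put
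\[
\mathbb E_t(y)=\int_0^\infty(h_t+s)^{-1}\Phi_t(y)(h_t+s)^{-1}ds .
\]
This is a ucp map which commutes with all symmetries. Fix $0\leq y\leq1$ and $\epsilon,r>0$. Set $A=h_t+\epsilon$ and $k=\Phi_t(y)$, so that $0\leq k\leq A$, and let
\[
D=\int_0^\infty(A+s)^{-1}k(A+s)^{-1}ds\leq1 .
\]
Two applications of the resolvent identity give
\[
rD-\log(A+rk)+\log A=r^2\int_0^\infty(A+s)^{-1}k(A+rk+s)^{-1}k(A+s)^{-1}ds .
\]
As $k(A+rk+s)^{-1}k\leq k$, the right side has norm at most $r^2$. By \eqref{eq:almost} and operator monotonicity of the logarithm, conjugation by $u$ moves each of $\log A$ and $\log(A+rk)$ by at most $\log c$ in norm. Therefore
\[
\|uDu^*-D\|\leq2r+2r^{-1}\log c .
\]
As $\epsilon$ decreases to $0$, the operator $D$ increases to $\mathbb E_t(y)$. Taking $r=\sqrt t$, we conclude that $\|u\mathbb E_t(y)u^*-\mathbb E_t(y)\|\to0$ as $t\to0$. Smooth unitaries generate $\cN$, so any pointwise weak limit point $\mathbb E$ of $(\mathbb E_t)$ takes values in the centre.

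(iii) Fix $z_0\in Z$. For $x\in\mathfrak n$ with $\phi(x^*x)=1$, the formula
\[
\theta_x(f)=\int_Jf(jz_0)\,j(x^*x)\,dj
\]
defines an equivariant ucp map $C(Z)\to\cN$. By \eqref{eq:orthogonality}, $\|\theta_x-\theta_{x'}\|\leq2\phi((x-x')^*(x-x'))^{1/2}$. Also $g\circ\theta_x=\theta_{g(x)}$ for every symmetry $g$. The image of $\mathfrak n$ is dense in the standard Hilbert space $L^2(\cN,\phi)$. By (F1), we can therefore choose $x$ along a net which is asymptotically $T$-invariant in this space. Any pointwise weak limit point of the maps $\theta_x$ has values in $\cN^T$.
\end{proof}

\begin{cor}\label{cor:PGL2}
Let $J=\PGL_2(\R)$, and let $S=\SL_2(\R)$ act on $\cN$ by symmetries. Suppose that there is no $J$-equivariant ucp map $C(\PP^1)\to\cN^S$. Then $\cN$ can be identified with $L^\infty(J)$ so that $J$ acts by left translation and $S$ acts by right translation through the natural map $S\to J$.
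\end{cor}

\begin{proof}
If $S$ acted trivially on $Z(\cN)$, then composing $\mathbb E$ with any state would give an $S$-invariant state on $\cN$. This is excluded by Proposition~\ref{prop:centre}(iii). So $S$ acts nontrivially on $Z(\cN)=L^\infty(J/J_1)$, necessarily through a continuous homomorphism to $N_J(J_1)/J_1$. This quotient thus has dimension at least $3$. It follows that $J_1$ is discrete and is normalised, hence centralised, by the identity component $J^\circ$. Therefore $J_1$ is trivial.

By (F2) and ergodicity, $\cN=L^\infty(J)$. The homomorphism $S\to J$ is nontrivial, so it is conjugate in $J$ to the natural one. Composing our identification with a right translation completes the proof.
\end{proof}

\section{Superrigidity of couplings}\label{sec:superrigidity}

Fix a coupling $\cD$ of $G$ and $H$. Theorem~\ref{thm:coupling} amounts to finding an $H$-valued random variable $\sg$ inside $\cD$. We first construct the random framed points $\sg s$, $s\in Y$, as sharp observables, and then show that they commute.

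\subsection{The boundary map}

\begin{lem}\label{lem:existence}
After replacing $\beta$ by $\beta\circ\iota$ if necessary, there is an $N$-invariant observable $\Theta$ on $Y$ with the following property. For every observable $\Theta'$ on $Y$ and all compact sets $C,C'\subseteq Y$ with $\kappa(C)\cap\kappa(C')=\emptyset$, we have
\begin{equation}\label{eq:finite}
\Tr\bigl(\Theta(C)\Theta'(C')\bigr)<\infty .
\end{equation}
\end{lem}

\begin{proof}
For $b\in\cD$, write $b_n=\alpha_{a^n}(b)$. Let $\mu_1\geq\mu_2\geq\mu_3$ denote the singular values, and put
\[
W_r=\{h\in H\mid\mu_2(h)\leq r\mu_3(h)\},\qquad W_r'=W_r\cup\iota(W_r).
\]
Outside $W_r'$, both $\mu_1/\mu_2$ and $\mu_2/\mu_3$ exceed $r$.

\smallskip\noindent\emph{Step 1: for some integrable $b$ and some $r$, the sequence $\Pi_{b_n}(1_{W_r'})$ does not tend weakly to zero.}
Assume the contrary. Let $h^+\in\cF$ be the flag spanned by the left singular vectors of $h$, in decreasing order, with a Borel choice in case of ties. For fixed $k\in H$, the distances between $(hk)^+$ and $h^+$, and between $(kh)^+$ and $kh^+$, tend to zero uniformly outside $W_r'$ as $r\to\infty$.

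For $f\in C(\cF)$, let $F_f(h)=f(h^+)$. Fix a free ultrafilter $\omega$, and let $\Theta_0(f)$ be the weak limit of $\Pi_{e_n}(F_f)$ along $\omega$. The second estimate on flags, together with our assumption, shows that $\Theta_0$ is an observable on $\cF$.

We claim that $\Theta_0$ is $S$-invariant. Let $b$ be integrable, put $Z_n=\alpha_{a^{-n}}(\Pi_b(\check F_f))$, and let $Z$ be the weak limit of $Z_n$ along $\omega$. For $k\in H$ and integrable $b'$, equation~\eqref{eq:symmetry} gives
\[
\Tr\bigl(b'(\beta_k(Z_n)-Z_n)\bigr)=\Tr\bigl(b\,\Pi_{b'_n}(F_f(\cdot\,k)-F_f)\bigr).
\]
This tends to zero by the first estimate on flags and our assumption. So $Z\in\cM$. For $g\in S$, which commutes with $a$, equations~\eqref{eq:symmetry} and~\eqref{eq:tau} now give
\[
\Tr\bigl(b\,\alpha_g(\Theta_0(f))\bigr)=\lim_{n\to\omega}\Tr\bigl(\alpha_g(e)Z_n\bigr)=\Tr\bigl(\alpha_g(e)Z\bigr)=\tau(Z).
\]
The right side does not depend on $g$. This proves the claim, which contradicts Lemma~\ref{lem:flags}.

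\smallskip\noindent\emph{Step 2: construction of $\Theta$.}
Replacing $\beta$ by $\beta\circ\iota$ if necessary, we may assume that $\Pi_{b_n}(1_{W_r})$ does not tend to zero. Let $y_1,y_2,y_3\in Y$ be the three coordinate projections, and let $h\in W_r$. Each matrix $y_ih^{-1}$ has norm at most $\mu_3(h)^{-1}$. By the Cauchy--Binet formula, for some $i$ the product of its two singular values is at least $(\sqrt3\mu_2(h)\mu_3(h))^{-1}$. Their ratio is then at most $\sqrt3r$. Thus $hy_i$ lies in a compact subset of $Y$ which depends only on $r$.

It follows that, for a suitable $i$ and a suitable free ultrafilter $\omega$, the weak limit
\[
\Theta(f)=\lim_{n\to\omega}\int_Hf(hy_i)\beta_h(b_n)\,dh\qquad(f\in C_0(Y))
\]
is not identically zero. It defines a positive $H$-equivariant measure on $Y$. For $u\in N$, we have $\|\alpha_u(b_n)-b_n\|_1=\|\alpha_{a^{-n}ua^n}(b)-b\|_1\to0$. By \eqref{eq:symmetry}, $\Theta$ is $N$-invariant. Its total mass lies in $\cM^N=\C1$, so after rescaling $b$ it is an observable.

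\smallskip\noindent\emph{Step 3: proof of \eqref{eq:finite}.}
Choose $f,f'\in C_c(Y)_+$ with $f\geq1_C$ and $f'\geq1_{C'}$ such that $f\otimes f'$ is compactly supported in $Y^{(2)}$. By Lemma~\ref{lem:pairs},
\[
c:=\sup_{y'\in Y}\int_Hf(hy_i)f'(hy')\,dh<\infty .
\]
Invariance of the trace gives
\[
\int_Hf(hy_i)\Tr\bigl(\beta_h(b_n)\Theta'(f')\bigr)\,dh
=\Tr\Bigl(b_n\,\Theta'\Bigl(\int_Hf(hy_i)f'(h\,\cdot)\,dh\Bigr)\Bigr)\leq c\Tr(b).
\]
The normal weight $\Tr(\cdot\,\Theta'(f'))$ is weakly lower semicontinuous. Hence $\Tr(\Theta(f)\Theta'(f'))\leq c\Tr(b)$.
\end{proof}

\begin{lem}\label{lem:point}
The observable $\Psi=\kappa_*\Theta$ on $X$ is sharp and $P$-invariant. Moreover, $\Theta(E)\Psi(E')=\Theta(E\cap\kappa^{-1}E')=\Psi(E')\Theta(E)$ for all Borel sets $E\subseteq Y$ and $E'\subseteq X$.
\end{lem}

\begin{proof}
Let $p\in P$. Since $P$ normalises $N$, the observable $\Theta'=\alpha_p\circ\Theta$ is $N$-invariant. For $C,C'$ as in \eqref{eq:finite}, the operator $\Theta(C)^{1/2}\Theta'(C')^{1/2}$ is an $N$-invariant vector in $L^2(\cD)$. By \eqref{eq:HM}, it is zero. Exhausting the fibres of $\kappa$ by compact sets and applying Lemma~\ref{lem:sharp}, we see that $\alpha_p\circ\Psi=\Psi$ and that $\Psi$ is sharp. The last assertion follows because $\Theta(E\cap\kappa^{-1}E')\leq\Psi(E')$ and $\Theta(E\setminus\kappa^{-1}E')\leq1-\Psi(E')$.
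\end{proof}

\subsection{Frames}

We now apply Section~\ref{sec:ergodic} in the fibres over $\Psi$.

\begin{proposition}\label{prop:frames}
There are sharp observables $\Xi_s$ on $Y$, indexed by $s\in Y$, such that
\begin{enumerate}
\item[\textup{(i)}] $\alpha_g\circ\Xi_s=\Xi_{gs}$ and $j_*\Xi_s=\Xi_{js}$ for $g\in G$ and $j\in J$;
\item[\textup{(ii)}] $\Tr(\Xi_s(C)\Xi_{s'}(C'))<\infty$ for all $s,s'\in Y$ and all compact $C,C'\subseteq Y$ with $\kappa(C)\cap\kappa(C')=\emptyset$;
\item[\textup{(iii)}] $\kappa_*\Xi_s\neq\kappa_*\Xi_{s'}$ whenever $\ker s\neq\ker s'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T<G$ be the stabiliser of $\Psi$, which contains $P$, and let $\cB$ be the relative commutant of $\Psi$ in $\cD$. The null sets of $\Psi$ are permuted by $H$, so $\Psi$ generates a copy of $L^\infty(H/P)$ in the centre of $\cB$. Write $\cB$ as in (F2), with fibre $\cB_0$.

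Let $\cB_1\subseteq\cB_0$ be the fixed-point algebra of $R<P<H$. It carries commuting actions of $J=P/R$ and of $T$, and $\cB_1^J=\cB^H\subseteq\cM$. Let $\cN\subseteq\cB_1$ be the fixed-point algebra of $N<T$. By \eqref{eq:HM}, the action of $J$ on $\cN$ is ergodic. The subgroup $P<T$ acts on $\cN$ by symmetries, with $N$ acting trivially.

For $f\in C_0(Y)$, the element $\Theta(f)\in\cB$ has a norm-continuous $H$-orbit. It is thus a continuous function on $H$, and we let $\theta(f)\in\cB_0$ be its value at the identity. Then $\Theta(f)(h)=\theta(f(h\,\cdot))$, so $\theta$ is nonzero, positive and equivariant for $P<H$. By Lemma~\ref{lem:point}, $\theta(f)$ depends only on the restriction of $f$ to $\kappa^{-1}(x_0)=P/R=J$. Since $R$ acts trivially on this fibre and $\Theta$ is $N$-invariant, we obtain a nonzero positive $J$-equivariant map $\theta\colon C_0(J)\to\cN$. In particular, the action of $J$ on $\cN$ is integrable.

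Identify $\PP^1$ with the set of flags through $x_0$. An equivariant ucp map $\theta'\colon C(\PP^1)\to\cN^S$ would give an $S$-invariant observable on $\cF$, by sending $f\in C(\cF)$ to the function $h\mapsto\theta'(f(h\,\cdot)|_{\PP^1})$. This is excluded by Lemma~\ref{lem:flags}. Corollary~\ref{cor:PGL2} therefore gives $\cN=L^\infty(J)$.

The group $P<T$ acts on $L^\infty(J)$ by right translation through a homomorphism $\varrho'\colon P\to J$, which agrees with $\varrho$ on $S$ and on $N$. For $p\in P$, the elements $\varrho'(p)$ and $\varrho(p)$ then induce the same automorphism of $J^\circ$. Hence $\varrho'=\varrho$.

The $\cN$-valued functions in $\cB$ form a copy of $L^\infty(H/R)=L^\infty(Y)$. This is a sharp observable $\Xi$ on $Y$, with $\kappa_*\Xi=\Psi$ and $\alpha_p\circ\Xi=(\varrho(p)^{-1})_*\Xi$ for $p\in P$. Setting $\Xi_{gy_0}=\alpha_g\circ\Xi$ gives a well-defined family satisfying (i).

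The equivariant map $\theta\colon C_0(J)\to L^\infty(J)$ is convolution with a nonzero positive measure. Thus $\Theta=\int_Jj_*\Xi\,d\nu(j)$ for a probability measure $\nu$ on $J$. If $K\subseteq J$ is compact and $\nu(K)>0$, then $\nu(K)\Xi(C)\leq\Theta(KC)$, while $\kappa(KC)=\kappa(C)$. So (ii) follows from \eqref{eq:finite} and (i).

Assertion (iii) says that $T=P$. Since $P$ is a maximal subgroup of $G$, the only alternative is $T=G$. In that case the formula $x\mapsto\tau(\int_Jj(x)\,dj)$ defines a $G$-invariant faithful normal semifinite weight on $\cB_1$. In the associated unitary representation of $G$, the elements of $C_c(J)\subseteq\cN$ are fixed by $N$, but they are not all fixed by $S$. This contradicts the Howe--Moore theorem.
\end{proof}

\subsection{Commutation}

Fix $(s,s')\in Y^{(2)}$. Let $x=\ker s$ and $x'=\ker s'$, and let $\ell$ be the projective line through $x$ and $x'$. For $C,C'$ as in Proposition~\ref{prop:frames}(ii), the operator
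\begin{equation}\label{eq:W}
W=\Xi_s(C)\,\Xi_{s'}(C')
\end{equation}
belongs to $L^2(\cD)$. Left multiplication by $\Xi_s$ and right multiplication by $\Xi_{s'}$ are commuting projection-valued measures on this Hilbert space. The joint spectral measures of the vectors $W$ are the restrictions to the sets $C\times C'$ of a single Radon measure $\fm$ on $Y^{(2)}$. It is determined by $\fm(C\times C')=\Tr(\Xi_s(C)\Xi_{s'}(C'))$.

\begin{lem}\label{lem:orbit}
The measure $\fm$ is nonzero and is concentrated on the $H$-orbit of $(s,s')$.
\end{lem}

\begin{proof}
If $\fm=0$, then Lemma~\ref{lem:sharp} gives $\kappa_*\Xi_s=\kappa_*\Xi_{s'}$, contrary to Proposition~\ref{prop:frames}(iii).

The measure $\fm$ is $H$-invariant. By Lemma~\ref{lem:pairs}, it is obtained by integrating Haar measure on the orbits against a finite measure $\bar\fm$ on $\PP^1\times\PP^1$. Consider the one-parameter group $(u_t)$ of transvections in $G$ for which $u_t-1$ has image $x$ and kernel $\ell$, when $t\neq0$. We have $u_ts=s$ and $u_ts'=j_ts'$, where $(j_t)$ is a nontrivial unipotent subgroup of $J$ fixing the point $s'(x)\in\PP^1$.

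Since $\alpha_{u_t}$ preserves the trace, Proposition~\ref{prop:frames}(i) shows that $\fm$ is invariant under $\id\times j_t$. So is $\bar\fm$. A finite measure with this invariance is concentrated on $\PP^1\times\{s'(x)\}$. Exchanging the roles of $s$ and $s'$, we find that $\bar\fm$ is concentrated at $(s(x'),s'(x))$.
\end{proof}

\begin{lem}\label{lem:commute}
The observables $\Xi_s$, $s\in Y$, generate an abelian von Neumann algebra.
\end{lem}

\begin{proof}
For a framed point $s$ and a line $\ell$ through $x=\ker s$, let $\Upsilon_{x,\ell}$ be the image of $\Xi_s$ under the map $y\mapsto y^{-1}(s(\ell))$. This is a sharp observable on the space of projective lines. By Proposition~\ref{prop:frames}(i), it depends only on $x$ and $\ell$, and $\alpha_g\circ\Upsilon_{x,\ell}=\Upsilon_{gx,g\ell}$. We claim that it does not depend on $x$.

Let $s,s',x,x',\ell$ be as above, and write $\Upsilon=\Upsilon_{x,\ell}$ and $\Upsilon'=\Upsilon_{x',\ell}$. Call $V\in\cD$ an \emph{intertwiner} if $\Upsilon(E)V=V\Upsilon'(E)$ for all Borel sets $E$. The intertwiners form a weakly closed subspace. It is invariant under $H$ and under the stabiliser $G_{x,x'}$ of the pair $(x,x')$ in $G$.

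For $(y,y')=(hs,hs')$, both $y^{-1}(s(\ell))$ and $y'^{-1}(s'(\ell))$ equal $h\ell$. By Lemma~\ref{lem:orbit}, the operators $W$ in \eqref{eq:W} are therefore intertwiners, and one of them is nonzero. For this $W$, put $V=WW^*W$. This is an intertwiner in $L^1(\cD)$. Because $W$ is a product of two projections,
\[
\Tr(V)=\Tr\bigl((W^*W)^2\bigr)>0 .
\]

The operator $|V^*|$ and all its $H$-translates commute with $\Upsilon$. Hence so do the spectral projections $p_m=1_{[0,m]}(\cI(|V^*|))$ of the positive element $\cI(|V^*|)\in L^1(\cM)$. Likewise, $p_m'=1_{[0,m]}(\cI(|V|))$ commutes with $\Upsilon'$. By the polar decomposition and the Cauchy--Schwarz inequality, the integral
\[
V_m=\int_Hp_m\,\beta_h(V)\,p_m'\,dh
\]
converges weakly to an element of $\cM$ of norm at most $m$. It is an intertwiner, and $\tau(V_m)=\Tr(p_mVp_m')\to\Tr(V)$ as $m\to\infty$. Choose $m$ with $\tau(V_m)\neq0$.

The group $G_{x,x'}$ is not compact. By \eqref{eq:HM} and the mean ergodic theorem, the weakly closed convex hull of the $G_{x,x'}$-orbit of $V_m$ contains $\tau(V_m)1$. So $1$ is an intertwiner, that is, $\Upsilon=\Upsilon'$. This proves the claim.

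We may now write $\Upsilon_\ell$ for $\Upsilon_{x,\ell}$. Any two lines $\ell,\ell'$ have a common point $x$. Thus $\Upsilon_\ell$ and $\Upsilon_{\ell'}$ are images of the same sharp observable, and they commute. Finally, a framed point $y$ is determined by the three lines $y^{-1}(q)$, where $q$ runs over three distinct points of $\PP^1$. So each $\Xi_s$ takes its values in the abelian algebra generated by the $\Upsilon_\ell$.
\end{proof}

\subsection{The group-valued observable}\label{subsec:group}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
We first treat a coupling of $G$ and $H$. Let $\cA=L^\infty(\Omega)$ be the algebra in Lemma~\ref{lem:commute}. It is invariant under both actions. Each $\Xi_s$ is given by a measurable map $\xi_s\colon\Omega\to Y$. Letting $\alpha$ and $\beta$ act on such maps as they act on functions, we have $\alpha_g\xi_s=\xi_{gs}$, $\beta_h\xi_s=h^{-1}\xi_s$ and $\xi_{js}=j\xi_s$.

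Let $(s,s')\in Y^{(2)}$ have kernels $x,x'$. The set where $\ker\xi_s\neq\ker\xi_{s'}$ is not null, and it is invariant under $H$ and $G_{x,x'}$. By \eqref{eq:HM}, it is conull. Lemmas~\ref{lem:orbit} and~\ref{lem:pairs} give a unique measurable map $\sg_{x,x'}\colon\Omega\to H$ such that
\[
(\xi_s,\xi_{s'})=(\sg_{x,x'}s,\ \sg_{x,x'}s').
\]
It depends only on the unordered pair $\{x,x'\}$. By uniqueness,
\begin{equation}\label{eq:g}
\beta_h\sg_{x,x'}=h^{-1}\sg_{x,x'},\qquad\alpha_g\sg_{x,x'}=\sg_{gx,gx'}\,g .
\end{equation}
The second formula shows that $(x,x')\mapsto\sg_{x,x'}$ is continuous for convergence in measure.

Let $x,x',x''$ be non-collinear points, and put $r=\sg_{x,x'}^{-1}\sg_{x,x''}$. This map is $H$-invariant, so it has a distribution with respect to $\tau$. Choose a unipotent $g\in G$ which fixes $x$ and $x'$ and satisfies $g^nx''\to x'$. By \eqref{eq:g},
\[
g^n\,\alpha_{g^n}(r)\,g^{-n}=\sg_{x,x'}^{-1}\,\sg_{x,g^nx''}\longrightarrow1
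\]
in measure. As $\tau$ is $G$-invariant, it follows that $g^nrg^{-n}\to1$ in measure, and hence almost everywhere along a subsequence. The entries of $g^nrg^{-n}$ are polynomials in $n$, so they are constant and $r=1$.

Thus $\sg_{x,x'}=\sg_{x,x''}$ for all non-collinear triples. Any two pairs of points are connected by a chain of such replacements, so $\sg=\sg_{x,x'}$ does not depend on the pair. By \eqref{eq:g}, the measure $\sE(E)=1_E(\sg)$ has the required equivariance with $\sigma=\id$. If $\beta$ was replaced by $\beta\circ\iota$ in Lemma~\ref{lem:existence}, we use $\iota(\sg)$ instead and obtain $\sigma=\iota$.

Now let $\cC$ be a coupling of lattices $\Gamma<G$ and $\Lambda<H$. Let $\cD$ be the algebra of bounded measurable functions $F\colon G\times H\to\cC$ satisfying
\[
F(g\gamma,h\lambda)=\alpha_\gamma^{-1}\beta_\lambda^{-1}(F(g,h)).
\]
We equip it with the left translation actions and with the trace obtained by integrating $\Tr(F(g,h))$ over $G/\Gamma\times H/\Lambda$. The function which equals a suitable multiple of $e$ on a product of fundamental domains satisfies condition (a) of Definition~\ref{def:coupling}. Conditions (b) and (c) pass from $\cC$ to $\cD$. So we obtain $\sE$ and $\sigma$ for $\cD$.

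For $f\in C_0(H)$, the element $\sE(f)$ has a norm-continuous $G\times H$-orbit, so it is a continuous function on $G\times H$. Its value $\sE_0(f)$ at $(1,1)$ defines a $\Gamma\times\Lambda$-equivariant $*$-homomorphism $\sE_0\colon C_0(H)\to\cC$. This homomorphism is nondegenerate, since $\sE(f)(g,h)=\sE_0(f(h\cdot\sigma(g)^{-1}))$. Its spectral measure is the required one.
\end{proof}

\section{Invariant subalgebras}\label{sec:invariant}

As in \cite[Proposition~5.5]{ADJS}, we locate an amenable invariant subalgebra by making it preserve a boundary point. For a coupling of lattices, $\sE$ denotes the measure constructed in Subsection~\ref{subsec:group}.

\begin{proposition}\label{prop:amenable}
In the setting of Theorem~\ref{thm:coupling}, let $A$ be an amenable von Neumann subalgebra of $\cD$ which is fixed pointwise by $\beta$ and is globally invariant under $\alpha$. Then $A$ commutes with $\sE$.
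\end{proposition}

\begin{proof}
First consider a coupling of $G$ and $H$. Replacing $\alpha$ by $\alpha\circ\sigma$, we may assume that $\sigma=\id$. For $x\in X$, let $\Psi_x$ be the image of $\sE$ under $h\mapsto hx$. Let $B<G$ be the upper triangular subgroup.

We claim that every $B$-invariant observable $\Theta$ on $X$ equals $\Psi_{x_0}$. For $f\in C_c(H)$, we have $\Tr(\sE(f))=\tau(\cI(\sE(f)))=\int_Hf$. So the pairing $\Tr(\sE(f)\Theta(f'))$ defines an $H$-invariant Radon measure on $H\times X$ whose first marginal is Haar measure. Hence there is a probability measure $\nu$ on $X$ with
\[
\Tr\bigl(\sE(f)\Theta(f')\bigr)=\int_H\int_Xf(h)f'(hz)\,d\nu(z)\,dh .
\]
Applying $\alpha_g$, $g\in B$, shows that $\nu$ is $B$-invariant, so $\nu=\delta_{x_0}$. Consequently, $\Psi_{x_0}(C)\Theta(C')=0$ for disjoint compact sets $C,C'\subseteq X$. The claim follows from Lemma~\ref{lem:sharp}.

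The observables on $X$ form a nonempty convex set, which is compact for pointwise weak convergence on $C(X)$. The unitaries of $A$ act on this set by conjugation. By Connes' theorem~\cite{Co76}, $A$ is generated by an amenable group of unitaries. Thus the observables commuting with $A$ form a nonempty compact convex subset. This subset is $G$-invariant, so it contains a fixed point of the solvable group $B$. By the claim, $\Psi_{x_0}$ commutes with $A$. Then so does every $\Psi_x$. Since $H$ acts faithfully on $X$, these observables generate the same algebra as $\sE$.

For a coupling of lattices, apply the above to the $A$-valued, $H$-invariant functions in the induced coupling. They form an amenable $G$-invariant algebra, isomorphic to $L^\infty(G/\Gamma)\bar\otimes A$. For $f\in C_0(H)$, we find that $\sE(f)(g,h)$ commutes with $A$ almost everywhere. By continuity, it does so at $(1,1)$.
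\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Let $\rho$ be the right regular representation of $\Lambda$, and consider
\begin{equation}\label{eq:tensor}
\cC=Q\bar\otimes\mathbb B(\ell^2\Lambda),\qquad\alpha_\gamma=\Ad\pi(\gamma),\qquad\beta_\lambda=\Ad(1\otimes\rho_\lambda),
\end{equation}
with the product trace. For finite $F\subseteq\Lambda$, let $p_F\in\cC$ be the projection onto $L^2(Q)\otimes\ell^2(F)$. Condition (a) of Definition~\ref{def:coupling} holds with $e=p_{\{1\}}$. Since $\cC^\Lambda=Q\bar\otimes L(\Lambda)$, condition (b) is our assumption on the relative commutant. Condition (c) is equivalent to $\pi(\Gamma)''\nprec Q\otimes1$ by \cite[Theorem~2.1]{Po}. Let $\sE$ be the resulting measure.

Let $D$ be a Borel fundamental domain for the left action of $\Lambda$ on $H$. Then $\cI(\sE(D))=1$, so $\sE(D)$ has trace $1$. Hence there is a projection $q$ of finite trace, of the form $\sE(F'D)$ with $F'\subseteq\Lambda$ finite, such that $\|\hat1-q\hat1\|<\epsilon/2$. Here $\hat z$ denotes $z$ viewed in $L^2(Q)\otimes\ell^2\Lambda$. Choose $F$ with $\Tr(q(1-p_F)q)<\epsilon^2/4$.

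Let $z\in A$ be a unitary. By Proposition~\ref{prop:amenable}, it commutes with $q$, so $\|\hat z-q\hat z\|<\epsilon/2$. For $x\in\cC_+$, we have $\langle x\hat z,\hat z\rangle=\Tr(zez^*x)\leq\Tr(x)$. Therefore $\|(1-p_F)q\hat z\|<\epsilon/2$, and $\|(1-p_F)\hat z\|<\epsilon$.
\end{proof}

\section{Group von Neumann algebras}\label{sec:group}

Lattices in $\SL_3(\R)$ are ICC, by the Borel density theorem. For a countable group $\Sigma$ and $z\in L(\Sigma)$, the \emph{height} of $z$ is
\[
h_\Sigma(z)=\max_{s\in\Sigma}|\tau(zv_s^*)| .
\]
We use the following theorem of Ioana, Popa and Vaes \cite[Theorem~3.1]{IPV}. If $\Sigma$ is ICC, $L(\Gamma)=L(\Sigma)$ and $\inf_{\gamma\in\Gamma}h_\Sigma(u_\gamma)>0$, then $u_\gamma=\chi(\gamma)wv_{\delta(\gamma)}w^*$ for an isomorphism $\delta\colon\Gamma\to\Sigma$, a character $\chi$ and a unitary $w$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $M=L(\Gamma)$ with $L(\Sigma)$ by means of $\theta$. Since $M$ is a II$_1$ factor, $\Sigma$ is infinite and ICC. Following~\cite{IPV}, consider the comultiplication $\Delta\colon M\to M\bar\otimes M$ given by $\Delta(v_s)=v_s\otimes v_s$, and put $\pi(\gamma)=\Delta(u_\gamma)$.

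As $\Sigma$ is ICC, the algebra $\pi(\Gamma)''=\Delta(M)$ has trivial relative commutant. As $v_s\to0$ weakly when $s\to\infty$, we have $\Delta(M)\nprec M\otimes1$ and $\Delta(M)\nprec1\otimes M$. So Theorem~\ref{thm:invariant} applies, with $\Lambda=\Gamma$, to each of the two tensor factors. Let $\cC=M\bar\otimes\mathbb B(\ell^2\Gamma)$ be the coupling~\eqref{eq:tensor}, and let $\sE$ be its measure.

Let $A\subseteq M\bar\otimes M$ be the algebra generated by the projections $\sE(E)$, where $E$ is invariant under left translation by $\Gamma$. It is abelian and is normalised by $\pi(\Gamma)$. Apply Theorem~\ref{thm:invariant} to both tensor factors. For each $\epsilon>0$, we obtain a finite subset of $\Gamma\times\Gamma$ outside which the Fourier coefficients of every unitary of $A$ have $\ell^2$-norm less than $\epsilon$. Thus the unitary group of $A$ is compact in $L^2$, and $A$ is atomic. The action of $\Gamma$ on $A$ is ergodic and trace-preserving, so $A$ is finite-dimensional.

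It follows that $\sE$ is concentrated on finitely many cosets $\Gamma h_1,\dots,\Gamma h_m$ of nonzero measure. The projections $q_i=\sE(\{h_i\})$ are nonzero and have finite trace. By equivariance, for each $\gamma\in\Gamma$ there are $\lambda(\gamma)\in\Gamma$ and $i(\gamma)\in\{1,\dots,m\}$ such that
\begin{equation}\label{eq:atoms}
U_\gamma q_1U_\gamma^*=q_{i(\gamma)},\qquad\text{where }U_\gamma=(1\otimes\rho_{\lambda(\gamma)})\Delta(u_\gamma).
\end{equation}

View $U_\gamma$ as a matrix with entries in $M$, indexed by $\Gamma\times\Gamma$. If $u_\gamma=\sum_sc_sv_s$, then each entry has the form $\sum_sc_s\tau(v_su_g)v_s$ for some $g\in\Gamma$. Since $\sum_s|\tau(v_su_g)|^2=1$, each entry has $L^2$-norm at most $h_\Sigma(u_\gamma)$.

Suppose that $h_\Sigma(u_{\gamma_n})\to0$. Then $\Tr(U_{\gamma_n}xU_{\gamma_n}^*x')\to0$ for all finite matrices $x,x'$ over $M$. By density, the same holds for all $x,x'\in L^2(\cC)$. Taking $x=q_1$ and $x'=q_1+\dots+q_m$ contradicts \eqref{eq:atoms}. Hence $\inf_\gamma h_\Sigma(u_\gamma)>0$, and the theorem of Ioana, Popa and Vaes gives the conclusion.
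\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embeddings}]
Write $L(\Lambda)^t=p(\mathbb M_m(\C)\otimes L(\Lambda))p$. The bimodule is $\cK=p(\C^m\otimes\ell^2\Lambda)$, and $\Gamma\times\Lambda$ acts on $\cC=\mathbb B(\cK)$ by conjugation. Let $e$ be the compression to $\cK$ of the projection onto $\C^m\otimes\delta_1$. It satisfies condition (a) of Definition~\ref{def:coupling}, and its usual trace is $t$. Condition (b) is our assumption. Condition (c) holds because the representation of $\Gamma$ on $\cK$ is contained in a multiple of the regular one. Let $\sE$ and $\sigma$ be given by Theorem~\ref{thm:coupling}.

For a Borel fundamental domain $D$ of $\Lambda$ in $H$, we have $\cI(\sE(D))=1=\cI(e)$. So the projection $\sE(D)$ has rank $t$, and $t$ is an integer. It also follows that $\sE$ is concentrated on finitely many cosets of $\Lambda$.

Let $h$ be an atom of $\sE$. By condition (b), $\sE(\Lambda h\sigma(\Gamma))=1$. Put $\delta(g)=h\sigma(g)h^{-1}$ and $\Gamma_0=\Gamma\cap\delta^{-1}(\Lambda)$. This subgroup has finite index, since $\Lambda h\sigma(\Gamma)$ consists of finitely many cosets. The stabiliser of $h$ in $\Gamma\times\Lambda$ is the graph of $\delta|_{\Gamma_0}$. Thus $\cK$ is induced from the representation of this graph on the finite-dimensional space $\sE(\{h\})\cK$.
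\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:out}]
If $t$ belongs to the fundamental group of $L(\Gamma)$, then so does $1/t$. By Theorem~\ref{thm:embeddings}, both are integers, so $t=1$.

By Theorem~\ref{thm:main}, the natural homomorphism from $\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma)$ to $\Out(L(\Gamma))$ is onto. For injectivity, suppose that $wu_\gamma w^*=\chi(\gamma)u_{\delta(\gamma)}$ for all $\gamma$. The moduli of the Fourier coefficients of $w$ are constant on the orbits of the action $g\mapsto\delta(\gamma)g\gamma^{-1}$. So the support of $w$ contains a finite orbit, which is a single point because $\Gamma$ is ICC. Therefore $\delta$ is inner, and comparing the coefficients at this point gives $\chi=1$.

Finally, $\SL_3(\Z)$ is perfect, and its outer automorphism group has order two and is generated by $\iota$~\cite{HR}.
\end{proof}

\begin{thebibliography}{99}

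\bibitem{AB} V.~Alekseev and R.~Brugger, \emph{A rigidity result for normalized subfactors}, J. Operator Theory \textbf{86} (2021); arXiv:1903.04895.

\bibitem{ADJS} T.~Amrutam, A.~Dudko, Y.~Jiang and A.~Skalski, \emph{Invariant von Neumann subalgebras of crossed products and tensor products}, arXiv:2610.19023.

\bibitem{AH} T.~Amrutam and Y.~Hartman, \emph{Subalgebras, subgroups and singularity}, Bull. Lond. Math. Soc. \textbf{56} (2024); arXiv:2208.06019.

\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{BF} U.~Bader and A.~Furman, \emph{An extension of Margulis's superrigidity theorem}, in: Dynamics, Geometry, Number Theory, Univ. Chicago Press, 2022.

\bibitem{Be} B.~Bekka, \emph{Operator-algebraic superrigidity for $\SL_n(\Z)$, $n\geq3$}, Invent. Math. \textbf{169} (2007).

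\bibitem{BH} R.~Boutonnet and C.~Houdayer, \emph{The noncommutative factor theorem for lattices in product groups}, J. \'Ec. polytech. Math. \textbf{10} (2023); arXiv:2207.13548.

\bibitem{BIP} R.~Boutonnet, A.~Ioana and J.~Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021); arXiv:1809.01881.

\bibitem{CIOS} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. \textbf{198} (2023).

\bibitem{Co76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).

\bibitem{Co80} A.~Connes, \emph{A factor of type II$_1$ with countable fundamental group}, J. Operator Theory \textbf{4} (1980).

\bibitem{Co82} A.~Connes, \emph{Classification des facteurs}, in: Operator Algebras and Applications, Proc. Sympos. Pure Math. \textbf{38}, Part~2, Amer. Math. Soc., 1982.

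\bibitem{Co89} A.~Connes, \emph{Compact metric spaces, Fredholm modules, and hyperfiniteness}, Ergodic Theory Dynam. Systems \textbf{9} (1989).

\bibitem{Fu} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999).

\bibitem{HLS} R.~H\o egh-Krohn, M.~B.~Landstad and E.~St\o rmer, \emph{Compact ergodic groups of automorphisms}, Ann. of Math. \textbf{114} (1981).

\bibitem{Ho} C.~Houdayer, \emph{Noncommutative ergodic theory of higher rank lattices}, Proceedings of the ICM 2022; arXiv:2110.07708.

\bibitem{HM} R.~Howe and C.~C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).

\bibitem{HR} L.~K.~Hua and I.~Reiner, \emph{Automorphisms of the unimodular group}, Trans. Amer. Math. Soc. \textbf{71} (1951).

\bibitem{IPV} A.~Ioana, S.~Popa and S.~Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. \textbf{178} (2013).

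\bibitem{IPR} I.~Ishan, J.~Peterson and L.~Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. \textbf{438} (2024).

\bibitem{Jo} V.~F.~R.~Jones, \emph{Ten problems}, in: Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.

\bibitem{KP} M.~Kalantar and N.~Panagopoulos, \emph{On invariant subalgebras of group $C^*$ and von Neumann algebras}, Ergodic Theory Dynam. Systems \textbf{43} (2023).

\bibitem{Oz} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004).

\bibitem{Pe} J.~Peterson, \emph{Character rigidity for lattices in higher-rank groups}, preprint, 2014.

\bibitem{Po} S.~Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006).

\bibitem{Ta} M.~Takesaki, \emph{Theory of Operator Algebras II}, Springer, 2003.

\bibitem{Zh1} S.~Zhou, \emph{On invariant subalgebras of noncommutative Poisson boundaries for higher rank lattices}, arXiv:2607.02450.

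\bibitem{Zh2} S.~Zhou, \emph{ICC property (T) groups without W$^*$-superrigidity}, arXiv:2608.02327.

\bibitem{Zi} R.~J.~Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
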